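\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}

\title[The weakly collisional Landau--Coulomb equation]{The Landau--Coulomb equation on the torus: global well-posedness in the weakly collisional regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the inhomogeneous Landau--Coulomb equation on $\T^3$ has a global smooth solution, which converges to a Maxwellian, whenever the product of the collision frequency and one fixed norm of the initial datum is small. The datum may be far from every Maxwellian and from every homogeneous state, and it may contain vacuum. Fast transport delocalizes the collisions, and the Fisher information in the velocity variable then controls the solution for all time.
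\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For the inhomogeneous Landau equation on the torus, global smooth solutions are known close to special states. Two basic cases have, to our knowledge, remained open: arbitrary data when collisions are rare, which is the usual regime of a plasma, and small data, which do not disperse on a torus. This paper settles both for Coulomb interactions.

We consider
\begin{equation}\label{landau}
\partial_tf+v\cdot\nabla_xf=\nu\,Q(f,f),\qquad (x,v)\in\T^3\times\R^3,
\end{equation}
where $\T^3=\R^3/\mathbb Z^3$, $\nu>0$ is the collision frequency, and
\begin{gather*}
Q(h,u)=\Div_v\big(A[h]\nabla_vu-b[h]u\big)=A[h]:D^2_vu+8\pi hu,\\
A[h]=N*_vh,\qquad b[h]=\Div_vA[h],\qquad N(z)=\frac1{|z|}\Big(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Big).
\end{gather*}
Let $\mathcal S$ be the Schwartz class on $\T^3\times\R^3$, let $\bk v=(1+|v|^2)^{1/2}$, and set
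\[
\|u\|_{X_n}=\max_{|\beta|\le n}\ \sup_{x,v}\ \bk v^n|\partial_{x,v}^\beta u|.
\]

\medskip
\noindent{\bf Main theorem.} {\em There are an integer $n$ and a constant $\varepsilon_0>0$ with the following property. Let $f_{in}\in\mathcal S$ be nonnegative and nonzero, and assume
\begin{equation}\label{small}
\nu\,\|f_{in}\|_{X_n}\le\varepsilon_0 .
\end{equation}
\begin{itemize}
\item (Global well-posedness) Equation \eqref{landau} has a unique nonnegative solution $f\in C^\infty([0,\infty);\mathcal S)$ with $f(0)=f_{in}$.
\item (Fisher information) The integral $\int|\nabla_vf|^2/f\,dx\,dv$ is bounded uniformly in time.
\item (Relaxation) As $t\to\infty$, $f(t)$ converges in $H^9(\T^3\times\R^3)$ to the global Maxwellian with the mass, momentum and energy of $f_{in}$.
\end{itemize}}
\medskip

Condition \eqref{small} covers three situations.
\begin{enumerate}
\item \emph{Every} nonnegative Schwartz datum has a global smooth solution once $\nu$ is small.
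\item For $\nu=1$, all data in a fixed ball of $X_n$ have global smooth solutions. No lower bound on the mass or the temperature is needed.
\item For $\nu=1$ and any profile $f_{in}$, the oscillating datum $f_{in}(jx,v)$ has a global smooth solution for all large integers $j$. Indeed, if $F$ solves \eqref{landau} with $\nu=1/j$, then $F(jt,jx,v)$ solves it with $\nu=1$.
\end{enumerate}
A quantitative version is given in Theorem \ref{quant}. We do not include a self-consistent field, we give no rate for the final relaxation, and our value of $n$ is very large.

The starting point is the work of Gualdani, Guillen, Pavlovi\'c, Taskovi\'c and Zamponi \cite{GGPTZ} on the fuzzy Landau equation, in which particles at $x$ and $y$ collide at a rate $\kappa(x-y)>0$. They show that delocalization makes the diffusion coercive everywhere, even in vacuum regions. They also show that the velocity Fisher information can grow only through a transport term, which is controlled by the spatial Fisher information.

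Equation \eqref{landau} has no such kernel, but for small $\nu$ transport plays its role. After a short time the coefficients $A[f]$ and $b[f]$ are close to their averages in $x$, which are the coefficients of the fuzzy equation with $\kappa\equiv1$. The resulting coercivity makes the spatial Fisher information decay, so the velocity Fisher information stays bounded. That bound is subcritical and controls the solution on the collisional time scale and beyond. All our estimates are polynomial in the size of the datum, and this is what produces the universal threshold \eqref{small}.

\medskip
{\bf Literature review.} Guo \cite{Guo} constructed global solutions near a Maxwellian, and Carrapatoso and Mischler \cite{CM} extended this to polynomial tails. In the weakly collisional regime, Chaturvedi, Luk and Nguyen \cite{CLN} treated perturbations of a Maxwellian of size $O(\nu^{1/3})$, for the harder system that includes the Poisson field. For the non-cutoff Boltzmann equation in the whole space, Bedrossian, Coti Zelati and Dolce \cite{BCD} treated small perturbations of size independent of $\nu$. Our data are not perturbations of a Maxwellian, and their size may be of order $\nu^{-1}$.

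Near vacuum, the results of Luk \cite{Luk} and Chaturvedi \cite{Ch} are set in $\R^3_x$ and rely on dispersion. See \cite{CL,Li} for recent related work on very soft potentials. On the torus a small solution does not decay, and collisions eventually change it by an amount comparable to its own size. Global solutions near spatially homogeneous states go back to Arkeryd, Esposito and Pulvirenti \cite{AEP} for the Boltzmann equation. We do not assume that the spatial variation is small relative to the datum.

For general data, local existence and smoothing are due to Henderson, Snelson and Tarfulea \cite{HST1,HST2}. Guillen and Silvestre \cite{GS} excluded blow-up in the homogeneous case. Global large-data results are known for the fuzzy equation \cite{GGPTZ} and for the Landau--Fermi--Dirac equation \cite{GH}, while singularities form for very hard potentials \cite{BCGJVY}.

Several tools below are borrowed. The vector field $\nabla_v+t\nabla_x$ is used as in \cite{Luk,CLN}. The multiplier in Section \ref{s:hypo} is a variant of those used for shear flows \cite{BVW}. The treatment of degenerate diffusion is Ole\u{\i}nik's \cite{OR}. The moment estimate combines ideas from \cite{V,CDH} with a time-dependent weight in the spirit of \cite{DFG}. Apart from standard analysis, the only theorem we quote is the Fisher information inequality of \cite{GS}.

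\subsection{Assumptions on the initial data}\label{s:data}
Let $M=\int f_{in}$. Writing the solution as $MF(\nu Mt,x,v)$, and renaming $F$ as $f$, we obtain
\begin{equation}\label{eq}
\partial_tf+\lambda v\cdot\nabla_xf=Q(f,f),\qquad \lambda=\frac1{\nu M},\qquad\int f_{in}=1 .
\end{equation}
We use this form from now on. A \emph{solution} is a nonnegative solution of \eqref{eq} that is smooth in time with values in $\mathcal S$. It conserves mass, momentum and energy. We fix
\begin{gather*}
\delta=10^{-5},\qquad m=10^5,\qquad m'=2m,\qquad n_0=8m'+16,\\
K=2+\|f_{in}\|_{X_{n_0}},\qquad t_0=\lambda^{-0.7},\qquad t_1=\lambda^{-0.55}.
\end{gather*}

\subsection{Notation}
The letters $c,C$ denote numerical constants, which may depend on fixed exponents. We write $X\lesssim Y$ if $X\le CK^CY$. We always assume that $\lambda\ge K^{N_0}$ with $N_0$ large, so that the finitely many constants $CK^C$ below are much smaller than $\lambda^\delta$. No constant depends on the length of a time interval.

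We put
\[
\bar f=\int_{\T^3}f\,dx,\qquad g=f-\bar f,\qquad\rho=\int_{\R^3}f\,dv .
\]
The Fourier variables of $(x,v)$ are $(k,\zeta)\in2\pi\mathbb Z^3\times\R^3$. For $1\le\Lambda\le\lambda$ and $0\le\theta\le\lambda$ let
\[
Z=(\Lambda\nabla_x,\ \nabla_v+\theta\nabla_x),\qquad\|u\|_{r,q}=\big\|\bk Z^r\big(\bk v^qu\big)\big\|_{L^2_{x,v}},
\]
where $\bk Z$ has symbol $(1+\Lambda^2|k|^2+|\zeta+\theta k|^2)^{1/2}$. Each component of $Z$ satisfies
\[
ZA[h]=A[Zh],\qquad ZQ(h,u)=Q(Zh,u)+Q(h,Zu).
\]
Uniformly in $\Lambda$ and $\theta$, we have $\|u\|_{L^\infty}\le C\|u\|_{4,0}$, $\|u\|_{L^\infty_xL^2_v}\le C\|u\|_{2,0}$, and, for $r_0,r_1\ge0$ and $\vartheta\in[0,1]$,
\begin{equation}\label{interp}
\|u\|_{r,q}\le C\|u\|_{r_0,q_0}^{1-\vartheta}\|u\|_{r_1,q_1}^{\vartheta}\quad\text{if } r=(1-\vartheta)r_0+\vartheta r_1,\quad q\le(1-\vartheta)q_0+\vartheta q_1 .
\end{equation}
To see \eqref{interp}, fix $k$ and remove $\theta$ by multiplying by $e^{i\theta k\cdot v}$. Then use the usual interpolation of weighted Sobolev spaces on $\R^3$, and H\"older's inequality in $k$.

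For nonnegative $u\in C^2$ we use Glaeser's inequalities
\begin{equation}\label{glaeser}
|\nabla u|^2\le2u\,\|D^2u\|_{L^\infty},\qquad|\nabla u(v)|^2\le Cu(v)\sup_{B_1(v)}\big(u+|D^2u|\big).
\end{equation}
In particular, for a solution, $|\nabla f|^2/f$ decays rapidly. This quotient and $\xi=\nabla_vf/f$ are set to zero where $f=0$.

\subsection{Organization of the paper}
Section \ref{s:apriori} contains the coercivity and moment estimates, and Section \ref{s:fisher} the estimate of the Fisher information. Section \ref{s:hypo} proves a hypocoercive inequality and the decay of $g$. Section \ref{s:reg} treats regularity. Section \ref{s:gwp} closes the argument.

\section{A priori estimates: coercivity and moments}\label{s:apriori}

\subsection{Bounds for the coefficients}
In this subsection all functions depend on $v$ only, and we write $|h|_*=\|\bk v^2h\|_{H^{-1/3}}$.

\begin{lemma}\label{coef}
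We have $|\int h|\le C|h|_*$, and for $q\ge0$
\begin{align}
\|\bk v^q(A[h]\nabla u-b[h]u)\|_2&\le C|h|_*\,\|\bk v^q\nabla u\|_2,\label{b1}\\
\|\bk v^{3/2}(A[h]\nabla u-b[h]u)\|_2&\le C\|\bk v^2h\|_{H^{-1}}\,\|\bk v^3(|u|+|\nabla u|)\|_\infty,\label{b2}\\
\|\bk v^{q+3/2}b[h]u\|_2&\le C\|h\|_2\,\|\bk v^{q-3/2}u\|_{H^1}^{1/2}\,\|\bk v^{q+9/2}u\|_2^{1/2}.\label{b3}
\end{align}
If $|h|\le B\bk v^{-4}$, then $|A[h]|\le CB\bk v^{-1}$ and $|b[h]|\le CB\bk v^{-2}$.
\end{lemma}

\begin{proof}
We have $|\hat N(\zeta)|\le C|\zeta|^{-2}$. Also $|\hat h(\zeta)|\le C\|\bk v^2h\|_{H^{-1}}$ for $|\zeta|\le1$, because $\bk v^{-2}e^{-i\zeta\cdot v}$ is bounded in $H^1$. With the Sobolev embeddings this gives
\[
\|A[h]\|_\infty+\|b[h]\|_3\le C|h|_*,\qquad\|A[h]\|_6+\|b[h]\|_2\le C\|\bk v^2h\|_{H^{-1}},\qquad\|b[h]\|_6\le C\|h\|_2 .
\]
Since $\Div(v\bk v^{2q-2})\ge\bk v^{2q-2}$, integration by parts gives $\|\bk v^{q-1}u\|_2\le2\|\bk v^q\nabla u\|_2$. Hence $\|\bk v^qu\|_6\le C\|\bk v^q\nabla u\|_2$. Now \eqref{b1}--\eqref{b3} follow from H\"older's inequality. For the last assertion, split the convolution at $|v-w|=\bk v/2$.
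\end{proof}

\subsection{Coercivity}

\begin{lemma}\label{coer}
If $h\ge0$, $\int h\ge\frac12$ and $\|\bk v^4h\|_2\le B$ with $B\ge1$, then
\[
cB^{-4}\bk v^{-3}\,\mathrm{Id}\le A[h]\le CB\bk v^{-1}\,\mathrm{Id}.
\]
\end{lemma}

\begin{proof}
Since $\int h\bk v^2\le CB$, the mass of $h$ outside the ball of radius $R=CB^{1/2}$ is at most $\frac18$. The part of this ball within distance $r$ of a line has volume at most $2\pi Rr^2$. It therefore carries mass at most $\frac18$ if $r^2=cB^{-5/2}$. For a unit vector $e$,
\[
e\cdot N(v-w)e=\frac{\operatorname{dist}(w,v+\R e)^2}{|v-w|^3}.
\]
Thus $e\cdot A[h]e\ge\frac14r^2(R+|v|)^{-3}$, which is the lower bound. For the upper bound, split the integral at $|v-w|=\bk v/2$ and use Cauchy--Schwarz on the inner part.
\end{proof}

\subsection{Moments}
Write $f_*=f(t,x,w)$, $\xi_*=\xi(t,x,w)$, and
\[
d(t,x)=\frac12\iint ff_*\,(\xi-\xi_*)\cdot N(v-w)(\xi-\xi_*)\,dv\,dw,\qquad\mathsf D(t)=\int_{\T^3}d\,dx .
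\]
The H-theorem $\frac d{dt}\int f\log f=-\mathsf D$ follows by testing with $\log(1+f/\eta)$ and letting $\eta\to0$, using \eqref{glaeser}. The energy bounds the entropy from below, so on any interval of existence
\begin{equation}\label{H}
\int\mathsf D\,dt\lesssim1 .
\end{equation}
Let $M_p=\int f\bk v^p\,dx\,dv$.

\begin{lemma}\label{mom}
Suppose that on $[t_1,T]$
\[
\rho\ge\tfrac12,\qquad\|\bar f\|_{L^3}\lesssim1,\qquad\|\bk v^4g\|_{L^\infty}+\|\bk v^4g\|_{L^\infty_xL^2_v}\lesssim(1+t)^{-1}.
\]
If $p\ge4$ and $M_p(t_1)\lesssim1$, then $M_p\lesssim1$ on $[t_1,T]$.
\end{lemma}

\begin{proof}
For $\tau\ge0$ let $\varphi=\bk v^{p+6}(\bk v^3+\tau)^{-2}$. Uniformly in $\tau$, the function $\varphi$ is radial, satisfies $|D^j\varphi|\le C\varphi\bk v^{-j}$ for $j\le2$, and $\bk v\,\partial\varphi/\partial\bk v\in[p\varphi,(p+6)\varphi]$.

\emph{Step 1: the weak form.} With $u=v-w$, at each $x$,
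\[
\int Q(f,f)\varphi\,dv=\iint ff_*J,\qquad J(v,w)=N(u):D^2\varphi(v)-\frac{2u}{|u|^3}\cdot\big(\nabla\varphi(v)-\nabla\varphi(w)\big).
\]
Put $\Theta(v,w)=\varphi(v)\big(-c\bk v^{-3}+C\bk v^{-4}\bk w^2\big)$. We claim that for suitable $c$ and $C$,
\begin{equation}\label{J}
J(v,w)+J(w,v)\le\Theta(v,w)+\Theta(w,v)\qquad\text{for }|u|\ge1 .
\end{equation}
Assume $\bk w\le\bk v$. If $\bk w\ge\bk v/10$, then $|J(v,w)|+|J(w,v)|\le C\varphi(v)\bk v^{-2}/|u|$, and \eqref{J} holds for large $C$. If $\bk w\le\bk v/10$, write the left side as $\ell(v,w)+\ell(w,v)$, where
\[
\ell(v,w)=N(u):D^2\varphi(v)-4|u|^{-3}u\cdot\nabla\varphi(v).
\]
We have
\[
\ell(v,0)=-2|v|^{-2}\partial_{|v|}\varphi\le-c\varphi\bk v^{-3},\qquad|\ell(v,w)-\ell(v,0)|\le C\varphi(v)\bk v^{-4}|w|,
\]
and $|\ell(w,v)|\le C\varphi(w)\bk w^{-3}$. This proves \eqref{J}.

For large $C$ we also have $\Theta\ge0$ when $|u|\le1$. Therefore
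\[
\int Q(f,f)\varphi\,dv\le\iint ff_*\Theta+\mathcal R,\qquad\mathcal R=\iint_{|u|\le1}ff_*J .
\]
We bound $\mathcal R$ in two ways:
\begin{equation}\label{R}
|\mathcal R|\le C\iint_{|u|\le1}\frac{ff_*\,\varphi\bk v^{-2}}{|u|},\qquad|\mathcal R|\le C\,d^{1/2}\int f\varphi\bk v^{-2}\,dv .
\end{equation}
The first bound is immediate. For the second, $N(u)u=0$ lets us integrate by parts without a boundary term:
\[
\mathcal R=-\frac12\iint_{|u|\le1}ff_*\,(\xi-\xi_*)\cdot N(u)\big(\nabla\varphi(v)-\nabla\varphi(w)\big).
\]
Now apply Cauchy--Schwarz, noting that $\varphi\bk v^{-2}$ has comparable values at $v$ and $w$.

\emph{Step 2: a differential inequality.} Fix $T'\in[t_1,T]$, take $\tau=\eta(T'-t)$ with $\eta$ a small numerical constant, and let $y(t)=\int f\varphi\,dx\,dv$. Then $y(t_1)\le M_p(t_1)$, $y(T')=M_p(T')$ and $\partial_t\varphi\le2\eta\varphi\bk v^{-3}$. By hypothesis, $\rho\ge\frac12$ and $\int f\bk v^2dv\lesssim1$ at every $x$. Hence
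\begin{equation}\label{y}
y'+c\int\bar f\varphi\bk v^{-3}\lesssim\int\bar f\varphi\bk v^{-4}+\int|\mathcal R|\,dx .
\end{equation}
The first term on the right is absorbed by the left side outside a ball of radius $\lesssim1$. Inside that ball $\varphi\lesssim(1+\tau)^{-2}$, which is integrable in time.

\emph{Step 3: $p=4$.} The second bound in \eqref{R} gives
\[
\int|\mathcal R|\,dx\le C\mathsf D^{1/2}\Big[\Big(\int\bar f\varphi\bk v^{-3}\Big)^{1/2}\Big(\int\bar f\varphi\bk v^{-1}\Big)^{1/2}+\|g\|_{0,4}\Big].
\]
Since $\varphi\bk v^{-1}\le\varphi^{3/4}$, Young's inequality turns \eqref{y} into
\[
y'\lesssim(1+\tau)^{-2}+(1+t)^{-2}+\mathsf D\,(1+y^{3/4}).
\]
By \eqref{H}, $M_4\lesssim1$ on $[t_1,T]$.

\emph{Step 4: general $p$.} Using Step 3 and the hypotheses,
\[
\int_{|u|\le1}\frac{f_*}{|u|}\,dw\le C\|\bar f\|_{L^1(B_1(v))}^{1/2}\|\bar f\|_{L^3}^{1/2}+C\sup_{B_1(v)}|g|\lesssim\bk v^{-2}.
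\]
The first bound in \eqref{R} now gives $\int|\mathcal R|\,dx\lesssim\int\bar f\varphi\bk v^{-4}$. So $y'\lesssim(1+\tau)^{-2}$, and $M_p(T')\lesssim1$.
\end{proof}

\section{Fisher information}\label{s:fisher}

Let
\[
I_v=\int\frac{|\nabla_vf|^2}f\,dx\,dv,\qquad I_x=\int\frac{|\nabla_xf|^2}f\,dx\,dv .
\]
Guillen and Silvestre \cite{GS} proved that the Fisher information does not increase along the homogeneous Landau--Coulomb equation. We use the infinitesimal form of their theorem. If $F(v)$ is smooth, positive and bounded by a Maxwellian, and the derivatives of $\log F$ grow at most polynomially, then
\begin{equation}\label{GS}
\int\Big(2\nabla\log F\cdot\nabla Q(F,F)-|\nabla\log F|^2Q(F,F)\Big)dv\le0 .
\end{equation}
The next statement is the counterpart, for local collisions, of the estimate of $I_v$ in \cite[Section 3]{GGPTZ}.

\begin{theo}\label{fisher}
Every solution satisfies, for $t'\le t$,
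\[
I_v(t)\le I_v(t')+2\lambda\int_{t'}^t(I_vI_x)^{1/2}.
\]
Moreover, $\|\bar f\|_{L^3}\le CI_v$ and $I_x\le C\|\bk v^4D_x^2g\|_{L^\infty}$.
\end{theo}

\begin{proof}
Let $\omega=\bk v^{-10}$ and $F=f+\eta\omega$ with $0<\eta\le1$. Inequality \eqref{GS} holds for $F(t,x,\cdot)$: apply it to $Fe^{-\epsilon|v|^2}$ and let $\epsilon\to0$ by dominated convergence. We have
\[
\partial_tF+\lambda v\cdot\nabla_xF=Q(F,F)-\eta S,\qquad S=Q(\omega,F)+Q(f,\omega).
\]
On a compact time interval, $|S|+|\nabla_vS|\le C_f\,\omega$, where $C_f$ depends on the solution but not on $\eta$. Commuting $\nabla_v$ with the transport operator and using \eqref{GS},
\[
\frac d{dt}\int\frac{|\nabla_vF|^2}F\le-2\lambda\int\frac{\nabla_vF\cdot\nabla_xF}F+2C_f\int\eta\omega\big(1+|\nabla_v\log F|^2\big).
\]
By convexity, $|\nabla F|^2/F\le|\nabla f|^2/f+\eta|\nabla\omega|^2/\omega$. Also $\eta\omega/F\le1$, and this ratio tends to zero where $f>0$. So after integration in time the last term tends to zero with $\eta$, and the first assertion follows.

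By convexity and Sobolev's inequality, $\|\bar f\|_{L^3}\le C\int|\nabla\bar f|^2/\bar f\le CI_v$. For the last assertion apply \eqref{glaeser} in $x$, noting that $D_x^2f=D_x^2g$.
\end{proof}

\section{A hypocoercive inequality}\label{s:hypo}

Let $\cM$ be the Fourier multiplier with symbol
\[
\sigma(k,\zeta)=\int_0^{\zeta\cdot k/|k|}\bk r^{-3/2}\,dr\quad(k\ne0),\qquad\sigma(0,\zeta)=0 .
\]
It is self-adjoint, commutes with $\nabla_v$, and satisfies $|\sigma|\le3$. Given $q\ge0$ and $B\ge1$, write $W=\bk v^{q-3/2}w$ and define
\[
\cE_q(w)=\|w\|_{0,q}^2+c_1B^{-2}(\cM W,W)_{L^2},\qquad\cD_q(w)=\sum_k\int\big(\bk\zeta^2+\lambda|k|\bk\zeta^{-3/2}\big)|\hat W|^2\,d\zeta .
\]
Here $c_1=c_1(q)$ is small, so that $\cE_q(w)$ is comparable to $\|w\|^2_{0,q}$. Young's inequality gives
\begin{equation}\label{gain}
\bk\zeta^2+\lambda|k|\bk\zeta^{-3/2}\ge(\lambda|k|)^{4/7}.
\end{equation}

\begin{theo}\label{hypo}
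Let $w$ be smooth in time with values in $\mathcal S$, and suppose
\[
\partial_tw+\lambda v\cdot\nabla_xw=\Div_v(A\nabla_vw-bw+F)+G,
\]
where $A$ is symmetric and
\[
B^{-1}\bk v^{-3}\le A\le B\bk v^{-1},\qquad|b|\le B\bk v^{-2},\qquad|\Div_vb|\le B\bk v^{-3}.
\]
Then
\[
\frac d{dt}\cE_q(w)+cB^{-2}\cD_q(w)\le CB\big(\|W\|_{L^2}^2+\|F\|_{0,q+3/2}^2\big)+C\|G\|_{0,q}\|w\|_{0,q}.
\]
The last term can be omitted if $G$ is independent of $x$ and $w$ has zero mean in $x$.
\end{theo}

\begin{proof}
The source $G$ contributes $2(G,\bk v^{2q}w+c_1B^{-2}\bk v^{q-3/2}\cM W)_{L^2}$. This is bounded as stated, and it vanishes in the special case. So assume $G=0$, and write $|||W|||=\|W\|_{L^2_xH^1_v}$. First,
\[
\frac d{dt}\|w\|_{0,q}^2=-2\int(A\nabla_vw+F)\cdot\nabla_v(\bk v^{2q}w)+\int\big(b\cdot\nabla\bk v^{2q}-\bk v^{2q}\Div_vb\big)w^2 .
\]
Apply Cauchy--Schwarz for the form $A$, together with $A\nabla\bk v^q\cdot\nabla\bk v^q\le CB\bk v^{2q-3}$. This gives
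\[
\frac d{dt}\|w\|_{0,q}^2\le-cB^{-1}|||W|||^2+CB\|W\|_{L^2}^2+C\|F\|_{0,q+3/2}|||W|||.
\]
Next, the weight commutes with transport, and $v\cdot\nabla_x$ becomes $-k\cdot\nabla_\zeta$ in Fourier variables. Since $k\cdot\nabla_\zeta\sigma\ge|k|\bk\zeta^{-3/2}$,
\[
\frac d{dt}(\cM W,W)\le-c\lambda\sum_k\int|k|\bk\zeta^{-3/2}|\hat W|^2-2\int(A\nabla_vw-bw+F)\cdot\nabla_v\big(\bk v^{q-3/2}\cM W\big).
\]
The last term is at most $C(B|||W|||+\|F\|_{0,q})|||W|||$. Multiply by $c_1B^{-2}$, add the two inequalities, and use Young's inequality.
\end{proof}

\begin{cor}\label{decay}
Let $f$ be a solution on $[t_0,T]$ with $\|g(t_0)\|_{0,m'}\lesssim1$. Suppose that on this interval
\begin{equation}\label{rough}
\rho\ge\tfrac12,\qquad\|\bk v^4f\|_{L^\infty}+\|\bk v^4f\|_{L^\infty_xL^2_v}+\|\nabla\bar f\|_{0,m'+3/2}\le\lambda^{2\delta}.
\end{equation}
Then $\|g\|_{0,m'}\lesssim1$ on $[t_0,T]$, and
\begin{equation}\label{gdecay}
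\|g(t)\|_{0,m}\lesssim[\lambda(1+t)]^{-300}\qquad\text{for }t_1\le t\le T .
\end{equation}
\end{cor}

\begin{proof}
We have $\partial_tg+\lambda v\cdot\nabla_xg=Q(f,g)+Q(g,\bar f)+G$ with $G$ independent of $x$. By Lemmas \ref{coef} and \ref{coer}, the coefficients $A[f]$ and $b[f]$ satisfy the hypotheses of Theorem \ref{hypo} with $B=\lambda^{0.001}$. Let $q\in\{m,m'\}$ and $F=A[g]\nabla\bar f-b[g]\bar f$. By \eqref{b1},
\[
\|F\|_{0,q+3/2}\le CB\|g\|_{0,2}\le CB\|g\|_{0,q-3/2}.
\]
Since $g$ has no zero mode, \eqref{gain} gives $\cD_q(g)\ge c\lambda^{4/7}\|g\|^2_{0,q-3/2}$. The term $cB^{-2}\lambda^{4/7}$ dominates both $CB^3$ and $\lambda^{0.56}$. Hence
\[
\frac d{dt}\cE_q(g)+\lambda^{0.56}\|g\|_{0,q-3/2}^2\le0 .
\]
The case $q=m'$ is the first assertion. For $q=m$, interpolation with that bound gives
\[
\cE_m(g)^{1+\frac3{2(m'-m)}}\lesssim\|g\|^2_{0,m-3/2}.
\]
Solving the differential inequality,
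\[
\|g(t)\|_{0,m}\lesssim\big(1+\lambda^{0.56}(t-t_0)\big)^{-(m'-m)/3}.
\]
For $t\ge t_1$ we have $\lambda^{0.56}(t-t_0)\ge c\lambda^{0.01}(1+t)$, and \eqref{gdecay} follows.
\end{proof}

\section{Regularity of solutions}\label{s:reg}

\subsection{Pointwise estimates}
The first estimate needs no coercivity. In this subsection $\Lambda=1$, $\theta=\theta(t)\ge0$, and
\[
\cN_{s,q}=\sup_{x,v}\ \bk v^q\Big(\sum_{|\beta|\le s}|Z^\beta f|^2\Big)^{1/2}.
\]

\begin{lemma}\label{bern}
For $q\ge4$ and $s\ge2$, every solution satisfies, in the sense of Dini derivatives,
\begin{align}
\cN_{0,q}'&\le C\cN_{0,4}\,\cN_{0,q},\label{N0}\\
\cN_{s,q}'&\le C|\theta'-\lambda|\,\cN_{s,q}+C(1+\theta)^2\sum_{j=2}^s\cN_{j,4}\,\cN_{s+2-j,q}.\label{Ns}
\end{align}
\end{lemma}

\begin{proof}
Let $A=A[f]$ and $L=\partial_t+\lambda v\cdot\nabla_x-A:D_v^2$. By Lemma \ref{coef}, $|A[Z^\beta f]|\le C\cN_{|\beta|,4}$. Since $Lf=8\pi f^2$, evaluating at a maximum point of $\bk v^qf$ gives \eqref{N0}.

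Put $w_\beta=Z^\beta f$, $U=\sum w_\beta^2$ and $\Gamma=\sum A\nabla_vw_\beta\cdot\nabla_vw_\beta$, with sums over $|\beta|\le s$. Then
\[
LU=-2\Gamma+2\sum w_\beta Lw_\beta .
\]
The function $Lw_\beta$ is a linear combination of terms
\[
(\theta'-\lambda)w_\gamma\ \ (|\gamma|=|\beta|),\qquad w_\gamma w_{\beta-\gamma},\qquad A[w_\gamma]:D_v^2w_{\beta-\gamma}\ \ (\gamma\ne0).
\]
Each $v$-derivative is a combination of components of $Z$ with coefficients at most $1+\theta$. So all these terms are accounted for in \eqref{Ns}, except those of the last kind with $|\gamma|=1$.

For these, apply \eqref{glaeser} to $e\cdot Ae\ge0$ along the flow of a component $Z_l$. For each unit vector $e$ this gives $|e\cdot(Z_lA)e|^2\le C\cN_{2,4}\,e\cdot Ae$. Diagonalizing the symmetric matrix $H=D_v^2w_{\beta-\gamma}$, we obtain
\[
|Z_lA:H|^2\le C\cN_{2,4}\operatorname{tr}(HAH)\le C(1+\theta)^2\cN_{2,4}\,\Gamma .
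\]
These terms therefore contribute at most $\Gamma+C(1+\theta)^2\cN_{2,4}U$ to $LU$. Evaluating at a maximum point of $\bk v^{2q}U$ gives \eqref{Ns}.
\end{proof}

\begin{cor}\label{local}
Each nonnegative $f_{in}\in\mathcal S$ has a unique maximal solution, defined on an interval $[0,T_*)$. If $T_*<\infty$, then $\sum_{|\beta|\le2}\|\bk v^4\partial^\beta f\|_{L^\infty}$ is unbounded on $[0,T_*)$.
\end{cor}

\begin{proof}
Take $\theta=0$. Inequality \eqref{Ns} is of Riccati type for $\cN_{2,4}$. Once $\cN_{2,4}$ is bounded, it bounds in turn every $\cN_{2,q}$, every $\cN_{s,4}$, and every $\cN_{s,q}$, since at each stage it is linear in the new quantity.

To construct a solution, set $f=f_{in}$ for $t\le0$ and solve
\[
\partial_tf+\lambda v\cdot\nabla_xf=Q\big(f(t-\eta),f\big)+\eta\Delta_{x,v}f .
\]
This is a linear parabolic problem on successive intervals of length $\eta$, and it preserves nonnegativity. The proof of Lemma \ref{bern} applies, with running suprema in time. So all seminorms are bounded, uniformly in $\eta$, on an interval that depends only on $\lambda$ and $\cN_{2,4}(0)$. The Arzel\`a--Ascoli theorem gives a solution, and the continuation criterion follows.

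The difference $h=f_1-f_2$ of two solutions satisfies $\partial_th+\lambda v\cdot\nabla_xh=Q(f_1,h)+Q(h,f_2)$. The maximum principle for $\bk v^4|h|$ and Gronwall's lemma give uniqueness.
\end{proof}

\subsection{$H^s$ regularity}
We use two choices of vector fields:
\[
\begin{array}{llll}
\text{(I)}&\Lambda=1,\ \theta=\lambda t,&s=11,&t_0\le t\le t_1;\\[2pt]
\text{(II)}&\Lambda=\lambda,\ \theta=0,&s=10,&t\ge t_1 .
\end{array}
\]
In both cases $\theta\le\lambda^{0.45}$. In case (I), $Z$ commutes with $\partial_t+\lambda v\cdot\nabla_x$. In case (II), the commutator of a component of $Z$ with this operator is zero or, up to sign, a component of $Z$.

\begin{theo}\label{Hs}
Consider case {\rm(I)} or {\rm(II)} on an interval $[t_*,T]$. Suppose that on this interval
\begin{gather}
\rho\ge\tfrac12,\qquad\|f\|_{0,m}+\|\bk v^4f\|_{L^\infty_xL^2_v}\lesssim1,\label{H1}\\
\|f\|_{s,0}\le\lambda^\delta,\qquad\sup_x|Z^\beta g|_*\le1\quad\text{for }|\beta|\le s-4 .\label{H2}
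\end{gather}
If $\|f(t_*)\|_{s,0}\lesssim1$, then $\|f\|_{s,0}\lesssim1$ on $[t_*,T]$.
\end{theo}

\begin{proof}
By Lemma \ref{coer}, Theorem \ref{hypo} applies with $A=A[f]$, $b=0$ and some $B\lesssim1$. In this proof, $c_K$ denotes a positive constant with $c_K^{-1}\lesssim1$.

\emph{Step 1: the basic dissipation.} Let $a=1+\|\nabla_vf\|^2_{0,3s}$. Apply Theorem \ref{hypo} with $w=f$, $F=-b[f]f$ and $q=3s+\frac32$. By \eqref{b3} and \eqref{H1},
\[
\frac d{dt}\cE_q(f)+c_K\cD_q(f)\lesssim1+\cD_q(f)^{1/2},\qquad\cE_q(f)\lesssim1 .
\]
Therefore
\begin{equation}\label{a}
\int_Ja\,dt\lesssim1\qquad\text{for every interval }J\subset[t_*,T]\text{ of length at most }1 .
\end{equation}

\emph{Step 2: the top-order quantities.} Let
\[
E=1+\sum_{|\beta|\le s}\cE_0(Z^\beta f),\qquad D=1+\sum_{|\beta|\le s}\cD_0(Z^\beta f).
\]
Then $E$ is comparable to $1+\|f\|_{s,0}^2$. The symbol of $\bk Z$ is at most $C(\bk\zeta+\lambda|k|)$. So \eqref{gain} and the definition of $\cD_0$ give
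\begin{equation}\label{Dcontrols}
\|f\|^2_{s+2/7,-3/2}+\|\nabla_vf\|^2_{s,-3/2}+\lambda\sum_{|\beta|\le s}\|\bk v^{-3/2}Z^\beta g\|^2_{L^2_xH^{-1}_v}\le CD .
\end{equation}
Put $\kappa=2/(7s+2)$. By \eqref{interp} and \eqref{H1}, for $1\le j\le s$,
\begin{gather}
E+\|f\|^2_{s,349}\lesssim D^{1-\kappa},\qquad\|f\|^2_{s-1,4}\lesssim E,\label{i1}\\
\|\bar f\|^2_{j-1/3,2}\lesssim E^{(j-1/3)/s},\qquad\|\nabla_vf\|^2_{s-j,3/2}\lesssim D^{1-j/s}a^{j/s}.\label{i2}
\end{gather}

The function $w=Z^\beta f$ solves the equation of Theorem \ref{hypo} with $\|G\|_{0,0}^2\le CE$ and
\[
F=-b[f]w+\sum_{0\ne\gamma\le\beta}\binom\beta\gamma\Big(A[Z^\gamma f]\nabla_vZ^{\beta-\gamma}f-b[Z^\gamma f]Z^{\beta-\gamma}f\Big).
\]
We estimate $\|F\|^2_{0,3/2}$, splitting $Z^\gamma f=Z^\gamma\bar f+Z^\gamma g$ in the coefficients. There are four kinds of terms.

(a) \emph{The term $b[f]w$.} By \eqref{b3} and \eqref{i1}, it contributes $\lesssim D^{1/2}\|f\|_{s,9/2}\lesssim D^{1-\kappa/2}$.

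(b) \emph{Coefficients $Z^\gamma\bar f$ with $|\gamma|=j\ge1$.} We have $|Z^\gamma\bar f|_*\le C\|\bar f\|_{j-1/3,2}$. By \eqref{b1} and \eqref{i2}, these terms contribute
\[
\lesssim E^{(j-1/3)/s}D^{1-j/s}a^{j/s}=D^{1-j/s}\big(aE^{1-1/(3j)}\big)^{j/s}\le D^{1-j/s}\big(aE^{1-1/(3s)}\big)^{j/s}.
\]

(c) \emph{Coefficients $Z^\gamma g$ with $1\le|\gamma|\le s-4$.} By \eqref{b1}, \eqref{H2} and \eqref{i2}, these contribute $\lesssim D^{1-1/s}a^{1/s}$.

(d) \emph{Coefficients $Z^\gamma g$ with $|\gamma|\ge s-3$.} Here $u=Z^{\beta-\gamma}f$ has order at most $3$. Therefore
\[
\|\bk v^3(|u|+|\nabla_vu|)\|_{L^\infty}\le C(1+\theta)\|f\|_{8,3}\lesssim\lambda^{0.45+\delta}.
\]
Interpolating the weight in $H^{-1}_v$, and using \eqref{Dcontrols} and \eqref{i1},
\[
\|\bk v^2Z^\gamma g\|^2_{L^2_xH^{-1}_v}\le C\|\bk v^{-3/2}Z^\gamma g\|_{L^2_xH_v^{-1}}^{1.98}\,\|Z^\gamma g\|_{0,349}^{0.02}\lesssim\lambda^{-0.99}D .
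\]
By \eqref{b2}, these terms contribute $\lesssim\lambda^{-0.08}D$.

\emph{Step 3: conclusion.} Sum the inequalities of Theorem \ref{hypo} over $\beta$. The terms (d) are absorbed because $\lambda$ is large. The others are handled by Young's inequality. We obtain
\[
E'+c_KD\lesssim aE^{1-1/(3s)}.
\]
Since $E\lesssim D$, the function $y=E^{1/(3s)}$ satisfies $y'+c_Ky\lesssim a$. By \eqref{a}, $y\lesssim1$ on $[t_*,T]$.
\end{proof}

\section{Global well-posedness}\label{s:gwp}

\begin{theo}\label{quant}
There is a number $N_0$ with the following property. If $f_{in}\in\mathcal S$ is nonnegative with unit mass, and $\lambda\ge K^{N_0}$, then the solution of \eqref{eq} is global. For all $t\ge\lambda^{-0.55}$ it satisfies
\[
\|f\|_{H^{10}}+\|\bk v^mf\|_{L^2}+I_v\lesssim1,\qquad\|f-\bar f\|_{H^9}\lesssim[\lambda(1+t)]^{-20}.
\]
\end{theo}

\begin{proof}
Let $f$ be the maximal solution of Corollary \ref{local}.

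\emph{Step 1: the initial layer $0\le t\le t_0$.} Since $Kt_1$ is small, \eqref{N0} gives
\begin{equation}\label{Linf}
\|\bk v^{n_0}f\|_{L^\infty}\lesssim1\qquad\text{for }t\le t_1,\ t<T_* .
\end{equation}
Take $\Lambda=1$ and $\theta=\lambda t$ in \eqref{Ns}. Then
\[
\cN_{11,4}'\le C(1+\lambda t)^2\cN_{11,4}^2,\qquad\int_0^{t_0}(1+\lambda t)^2dt\le C\lambda^{-0.1}.
\]
Hence $\cN_{11,4}\le CK$ up to time $t_0$. It follows that $T_*>t_0$, and that $\|f(t_0)\|_{11,0}\lesssim1$ for the vector fields (I).

\emph{Step 2: delocalization, $t_0\le t\le t_1$.} We use the vector fields (I), for which $\theta\ge\lambda^{0.3}$. For $k\ne0$ we have $\theta\le\bk\zeta\bk{\zeta+\theta k}$. So every $h$ with zero mean in $x$ satisfies the phase mixing estimate
\[
\sup_x|h|_*\le C\theta^{-1/3}\|h\|_{3,2}.
\]
Suppose that $\|f\|_{11,0}\le\lambda^\delta$ on $[t_0,T]$, where $T\le t_1$ and $T<T_*$. By \eqref{Linf} and \eqref{interp}, $\|f\|_{10,2}\lesssim\lambda^\delta$. Hence
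\[
\sup_x|Z^\beta g|_*\lesssim\lambda^{-0.1+\delta}\qquad\text{for }|\beta|\le7 .
\]
In particular $\rho=1+\int g\,dv\ge\frac12$. Together with \eqref{Linf}, this verifies \eqref{H1} and \eqref{H2}. Theorem \ref{Hs} improves the assumed bound to $\|f\|_{11,0}\lesssim1$. By continuity and Corollary \ref{local}, $T_*>t_1$ and this bound holds on all of $[t_0,t_1]$.

Condition \eqref{rough} now holds on $[t_0,t_1]$, by \eqref{Linf} and \eqref{interp}. Corollary \ref{decay} gives $\|g(t_1)\|_{0,m}\lesssim\lambda^{-300}$. Interpolating with the bound of order $11$,
\[
\|g(t_1)\|_{10,0}\lesssim\lambda^{-300/11}.
\]
Passing from the vector fields (I) to (II) changes this norm by a factor of at most $C\lambda^{10}$, and does not change the norms of $\bar f$. So, for the vector fields (II),
\begin{equation}\label{start}
\|f(t_1)\|_{10,0}+\|f(t_1)\|_{0,2m'+3}+M_{8m'+12}(t_1)+I_v(t_1)\lesssim1,\qquad\rho(t_1)\ge\tfrac34 .
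\end{equation}
The bound on $I_v(t_1)$ follows from \eqref{glaeser} and $\|f(t_1)\|_{6,4}\lesssim1$.

\emph{Step 3: all later times.} We use the vector fields (II). Suppose that on $[t_1,T]$, with $T<T_*$,
\begin{equation}\label{boot}
\rho\ge\tfrac12,\qquad\|f\|_{10,0}+\|g\|_{0,m'}+\|\bar f\|_{0,2m'+3}\le\lambda^\delta .
\end{equation}
By \eqref{start} this holds for $T$ close to $t_1$. We improve it in four stages, with constants that depend neither on $T$ nor on $\lambda$.

\emph{Decay of $g$.} By \eqref{interp}, \eqref{boot} implies \eqref{rough}. Corollary \ref{decay}, applied on $[t_0,T]$, gives $\|g\|_{0,m'}\lesssim1$ and \eqref{gdecay}. Interpolating with \eqref{boot},
\begin{equation}\label{gsmall}
\|g\|_{9,4}\le C\|g\|_{0,m}^{1/10}\|g\|_{10,0}^{9/10}\lesssim[\lambda(1+t)]^{-20}.
\end{equation}
In particular $\rho\ge\frac34$.

\emph{Fisher information.} By Theorem \ref{fisher} and \eqref{gsmall}, $I_x\lesssim[\lambda(1+t)]^{-20}$. So $\lambda\int_{t_1}^TI_x^{1/2}dt\le1$. Theorem \ref{fisher} and \eqref{start} then give $I_v\lesssim1$ and $\|\bar f\|_{L^3}\lesssim1$.

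\emph{Moments.} The hypotheses of Lemma \ref{mom} are now verified, so $M_{8m'+12}\lesssim1$. By H\"older's inequality,
\[
\|\bar f\|_{0,2m'+3}\le\|\bar f\|_{L^3}^{3/4}M_{8m'+12}^{1/4}\lesssim1 .
\]

\emph{Regularity.} These bounds and \eqref{gsmall} give \eqref{H1} and \eqref{H2}. Theorem \ref{Hs} yields $\|f\|_{10,0}\lesssim1$.

Thus \eqref{boot} holds with strict inequalities on $[t_1,T]$, and by continuity it persists on $[t_1,T_*)$. It bounds $\|f\|_{6,4}$, so $T_*=\infty$ by Corollary \ref{local}. The stated estimates were obtained along the way, since the norms (II) dominate the usual Sobolev norms.
\end{proof}

\begin{proof}[Proof of the main theorem]
Let $\vartheta=1/N_0$, and fix an integer $n\ge(n_0+6)N_0$. The Gagliardo--Nirenberg inequality, applied on $\T^3\times B_1(v)$ for each $v$, gives
\[
\|u\|_{X_{n_0}}\le C\|u\|_{L^1}^{1-\vartheta}\|u\|_{X_n}^\vartheta .
\]
We apply this to the normalized datum $f_{in}/M$ of Section \ref{s:data}, whose $X_n$ norm is at least a numerical constant. We find
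\[
K^{N_0}\le\frac{C\|f_{in}\|_{X_n}}M=C\lambda\,\nu\|f_{in}\|_{X_n}.
\]
If $\varepsilon_0$ is small, \eqref{small} therefore implies $\lambda\ge K^{N_0}$. Theorem \ref{quant} gives global existence and the bound on $I_v$ for $t\ge t_1$. On $[0,t_1]$, $I_v$ is bounded by \eqref{glaeser}.

It remains to prove relaxation, which we do for the normalized solution. By Theorem \ref{quant}, the family $\{f(t):t\ge t_1\}$ is relatively compact for the norm $\|\bk v^4\cdot\|_{H^9}$. By \eqref{H}, there are times $t_j\to\infty$ with $\mathsf D(t_j)\to0$ and $f(t_j)\to f_\infty$ in this norm. The limit is independent of $x$, has the conserved mass, momentum and energy, and satisfies
\[
N(v-w)\big(f_\infty(w)\nabla f_\infty(v)-f_\infty(v)\nabla f_\infty(w)\big)=0\qquad\text{for all }v\ne w .
\]
So for $v,w$ in the open set $\{f_\infty>0\}$, the difference $\nabla\log f_\infty(v)-\nabla\log f_\infty(w)$ is parallel to $v-w$. As in the usual H-theorem, it follows that $\nabla\log f_\infty=v_0-\alpha v$ on this set, for some $v_0\in\R^3$ and $\alpha\in\R$. By continuity the set has no boundary, and $f_\infty$ is the Maxwellian of the theorem.

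The relative entropy $\int f\log(f/f_\infty)$ is nonincreasing and tends to zero along $t_j$. By the Csisz\'ar--Kullback inequality, $f(t)\to f_\infty$ in $L^1$. By compactness, the convergence holds in $H^9$.
\end{proof}

\end{document}
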